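\documentclass[]{amsart}

\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Ybar}{{\overline Y}}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}

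\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Algebraic families of locally trivial torsors of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \ge 2$ we construct, over a number field depending on $n$, a nonisotrivial pencil of genus one curves in which every rational fiber is an element of order $n$ in the Tate-Shafarevich group of its Jacobian. We also show that on any elliptic surface over $\PP^1$ of geometric genus $p_g$, after a finite extension of the ground field, a positive proportion of the fibers have $(\Z/n\Z)^{2p_g}$ in their Tate-Shafarevich group. Both results follow from a formula expressing the Cassels-Tate pairing in a pencil as an Artin symbol of the denominator of the parameter.
\end{abstract}

\maketitle

\section{Introduction}
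Let $A$ be an abelian variety over a global field $K$. The torsors under $A$ which have a point over each completion of $K$ make up the {\em Tate-Shafarevich group} $\Sha(A)$, and its nonzero elements are counterexamples to the Hasse principle. When $A$ is an elliptic curve over a number field, an element of order $n$ is a curve of genus one on which the least positive degree of a rational divisor is $n$ \cite{Cassels}.

Colliot-Th\'el\`ene and Poonen \cite{CTPoonen} found that such counterexamples can move in algebraic families. They constructed families of torsors over the projective line in which {\em every} rational fiber is a nonzero element of $\Sha$. Their torsors have order $2$ under abelian surfaces, or are plane cubics with nonconstant $j$-invariant; an explicit family of cubics is given in \cite{Poonen}. These families are obtained from del Pezzo surfaces violating the Hasse principle, which confines them to small orders. This leaves the question of which orders can occur. We know of no earlier nonisotrivial pencil of genus one curves of this kind, over any number field, for an order $n \ge 5$.

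More is known if one asks only for some of the fibers. Individual elliptic curves with elements of large order in $\Sha$ exist over suitable number fields, by work of Kloosterman \cite{Kloosterman} and of Clark and Sharif \cite{ClarkSharif}. Bhargava \cite{Bhargava} proved that a positive proportion of plane cubics over $\Q$ fail the Hasse principle. Bhargava, Klagsbrun, Lemke Oliver and Shnidman \cite{BKLS} and Shnidman and Weiss \cite{ShnidmanWeiss} obtained elements of prescribed order for a positive proportion of the quadratic twists of certain abelian varieties admitting isogenies. These density results depend on estimates for Selmer groups, which are available only in special families.

We show that every order occurs, and indeed every finite abelian group.

\begin{Theorem}
\label{AllFibers}
Let $G$ be a finite abelian group. There exist a number field $K$, an open set $V \subset \PP^1_K$ containing $\PP^1(K)$, an elliptic curve $E \to V$ with nonconstant $j$-invariant and a homomorphism $G \to \HH^1(V,E)$ whose specialization at every $s \in \PP^1(K)$ is an embedding $G \hookrightarrow \Sha(E_s)$.
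\end{Theorem}

If a positive proportion of the fibers suffices, then the family can be prescribed. Here and below the elements of a number field are ordered by height.

\begin{Theorem}
\label{Proportion}
Let $Y$ be a smooth, projective and geometrically simply connected surface of geometric genus $p_g \ge 1$ over a number field $k$, and let $Y \to \PP^1_k$ be a morphism with a section. Let $J_b$ denote the Jacobian of the fiber above $b$. For every $n \ge 2$ there is a finite extension $K/k$ such that $\Sha(J_b/K)$ contains $(\Z/n\Z)^{2p_g}$ for a set of $b \in K$ of positive lower density.
\end{Theorem}

This applies to every elliptic surface over $\PP^1$ with a section and with $p_g \ge 1$, since such a surface is simply connected. Both theorems are unconditional. We stress that in both the field $K$ depends on the group. Over $\Q$ we obtain the analogue of Theorem \ref{AllFibers} only for abelian varieties of higher dimension (Remark \ref{OverQ}). We prove nothing about whether every prime is the order of an element of $\Sha$ for some elliptic curve over $\Q$; as far as we know this is open.

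Our proofs involve no bound on a Selmer group or a Mordell-Weil rank. They rest on Theorem \ref{Reciprocity} below, which attaches a character $\chi$ of the Galois group of $K$ to a pair of torsors over $K(t)$. The Cassels-Tate pairing of the fibers above $b$ is the value of $\chi$ on the denominator of $b$, while the pairing of the reductions modulo a prime $v$ is the value of $\chi$ on $v$. So a pairing which occurs over $\F_v(t)$ also occurs for many fibers over $K$. Over $\F_v(t)$ the Tate-Shafarevich group is the Brauer group of a surface, and can be read off from the action of Frobenius on cohomology.

Several of the ingredients come from earlier work. The use of $\HH^3(K(t),\Gm) = 0$ to follow a Brauer class through the fibers of a pencil is taken from Harari's fibration method \cite{Harari}. The base change which confines all rational fibers to given local neighborhoods is the device of \cite{CTPoonen,Poonen}. The overall plan is analogous to the construction of ideal classes by specializing torsion line bundles, as in \cite{GillibertLevin}.

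\section{Specializing the pairing}
We use the description of the Cassels-Tate pairing by means of the Brauer group (see \cite{Manin}, \cite[Remark I.6.11]{ADT}, and \cite[Section 12]{PoonenStoll} for the comparison with other definitions). Let $A$ be an abelian variety over a field $L$, with dual $\hat A$, and let $T$ and $T'$ be torsors under $A$ and $\hat A$. Write $\Br_1(T)$ for the kernel of $\Br(T) \to \Br(\overline T)$, where the bar denotes passage to a separable closure. There is an exact sequence
\begin{equation}
\label{HS}
\Br(L) \to \Br_1(T) \to \HH^1(L,\Pic \overline T) \to \HH^3(L,\Gm)\,.
\end{equation}
We say that $\alpha \in \Br_1(T)$ {\em represents} $T'$ if its image is the class obtained from $T'$ through $\hat A(\overline L) = \Pic^0 \overline T \subset \Pic \overline T$. If $L$ is a global field, $T$ and $T'$ are everywhere locally trivial and $\alpha$ represents $T'$, then
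\begin{equation}
\label{CT}
\langle T,T' \rangle = \sum_w \inv_w \alpha(P_w)
\end{equation}
for any choice of local points $P_w \in T(L_w)$. This pairing is bilinear. On the $\ell$-primary parts, for $\ell$ different from the characteristic, its kernels are the maximal divisible subgroups \cite[Theorem I.6.13]{ADT}.

Now let $K$ be a number field and $F = K(t)$. For a closed point $c$ of $\PP^1_K$ let $\kappa(c)$ be the residue field, $\calO_c$ the henselized local ring and $F_c$ its field of fractions. Let $U \subset \PP^1_K$ be a nonempty open set with $0 \notin U$, and let $A \to U$ be an abelian scheme. We call a torsor $T \to U$ under $A$ {\em admissible} if $T(F_c) \ne \emptyset$ for every $c \notin U$. No condition is placed on the fibers above points of $U$.

If $S$ is a finite set of places of $K$ containing the archimedean ones and $b \in K^\times$, let
\[ \fd(b) = \prod_{v \notin S} \fp_v^{\max(0,-\ord_v(b))} \]
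be the denominator of $b$ away from $S$. A character of the Galois group which is unramified outside $S$ is evaluated on such ideals through the Artin map.

\begin{Theorem}
\label{Reciprocity}
Let $T$ and $T'$ be admissible torsors under $A$ and $\hat A$. There exist a finite set $S$ of places of $K$, a character $\chi \in \HH^1(K,\Q/\Z)$ unramified outside $S$, and neighborhoods $\Omega_v$ of $0$ in $K_v$ for the noncomplex $v \in S$, with the following properties.
\begin{enumerate}
\item If $b \in K^\times$ lies in every $\Omega_v$, then $b \in U(K)$, the fibers $T_b$ and $T'_b$ are everywhere locally trivial, and
\[ \langle T_b,T'_b \rangle = \chi(\fd(b))\,. \]
\item If $v \notin S$, then the reductions $T_v$ and $T'_v$ modulo $v$ are everywhere locally trivial torsors over $\F_v(t)$, and
\[ \langle T_v,T'_v \rangle = \chi(\Frob_v)\,. \]
\end{enumerate}
\end{Theorem}

\begin{proof}
Extend $T \to U$ to a proper morphism $X \to \PP^1_K$ with $X$ a smooth variety. By Tsen's theorem and Hilbert's Theorem 90,
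\[ \HH^3(F,\Gm) = \HH^3(K,\overline K(t)^\times) = \HH^3(K,\Gm) \oplus \bigoplus_{c \in \Aff^1_K} \HH^3(\kappa(c),\Z)\,, \]
and each summand vanishes by class field theory \cite[Corollaries I.4.17 and I.4.21]{ADT}. By (\ref{HS}) some $\alpha \in \Br_1(X_F)$ represents the generic fiber of $T'$.

We first show that the ramification of $\alpha$ comes from the base. More precisely, for each closed point $c$ there is an $r_c \in \HH^1(\kappa(c),\Q/\Z)$ such that $\alpha - \beta$ is unramified along every component of $X_c$ whenever $\beta \in \Br(F)$ has residue $r_c$ at $c$.

Suppose $c \in U$. Over the maximal unramified extension of $F_c$ the torsor $T'$ has a point, and this field has trivial Brauer group. By (\ref{HS}) the class $\alpha$ vanishes over it. So the residue of $\alpha$ along the geometrically integral fiber $X_c$ dies over $\overline{\kappa(c)}$, and is therefore the image of a unique $r_c \in \HH^1(\kappa(c),\Q/\Z)$. This $r_c$ has the required property, and it is zero for almost all $c$.

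Suppose $c \notin U$. As $T'$ is admissible, over $F_c$ the class $\alpha$ comes from some $\beta_c \in \Br(F_c)$. Let $r_c$ be the residue of $\beta_c$. If $\beta$ has the same residue, then $\beta_c - \beta \in \Br(\calO_c)$. Hence $\alpha - \beta$ extends over $X \times_{\PP^1} \calO_c$, and its residues along $X_c$ vanish.

By Faddeev's exact sequence \cite[Section 1.5]{CTS}, some element of $\Br(F)$ has residue $r_c$ at every $c \in \Aff^1_K$. After subtracting it from $\alpha$ we may take $r_c = 0$ for all $c \ne \infty$. Let $\chi$ be the character for which the class $-(\chi,t)$, where $(\chi,t)$ is the cyclic algebra, has residue $r_\infty$ at $\infty$. By purity \cite[Section 3.7]{CTS},
\begin{equation}
\label{Extend}
\alpha \in \Br(X_{\PP^1 \setminus \infty}) \qquad \text{and} \qquad \alpha + (\chi,t) \in \Br(X_{\PP^1 \setminus 0})\,.
\end{equation}

For each $c \notin U$ choose an \'etale map $W_c \to \PP^1_K$, with a point $w_c$ above $c$ having residue field $\kappa(c)$, such that $T$ and $T'$ have sections over $W_c \times_{\PP^1} U$. For $c = 0$ the section of $T$ extends by properness to a morphism $z : W_0 \to X$. Subtracting an element of $\Br(K)$ from $\alpha$, we arrange that $\alpha(z(w_0)) = 0$. Since $\Br(\calO_0) = \Br(K)$, we can then shrink $W_0$ around $w_0$ so that $z^*\alpha = 0$.

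Next we spread these data out over the ring $\calO_S$ of $S$-integers. Let $\calU \subset \PP^1_{\calO_S}$ be the complement of the closures of the points $c \notin U$. For $S$ large enough the following hold. The abelian schemes and torsors extend over $\calU$, the torsor $T$ as part of a proper model $\calX \to \PP^1_{\calO_S}$ of $X$. The character $\chi$ is unramified outside $S$. The two classes in (\ref{Extend}) extend over the corresponding open subsets of $\calX$, and differ by $(\chi,t)$ on the intersection. Each $W_c$ extends to an \'etale $\calW_c \to \PP^1_{\calO_S}$ which maps the closure of $w_c$ isomorphically onto that of $c$, and the sections extend over $\calW_c \times_{\PP^1} \calU$.

The fact that $\alpha$ represents $T'$ is expressed by finitely many relations among divisors and rational functions defined over a finite Galois extension of $F$. It therefore remains true in the fibers above a dense open subset of $\calU$. Enlarging $S$, we may assume that it is true over $\F_v(t)$ for every $v \notin S$. It is also true above all $b \in U(K)$ outside a finite set.

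Let $v \notin S$. Let $R$ be either the ring of integers of $K_v$ or the completed local ring of $\PP^1_{\F_v}$ at a closed point, and let $L$ be its field of fractions. Consider $x \in \PP^1(R)$ with generic point in $\calU \setminus \infty$. Then $T_x$ and $T'_x$ have $L$-points. Indeed, if $x \in \calU(R)$ this follows from Lang's theorem and Hensel's lemma. Otherwise $x$ meets the closure of some $c \notin U$, and Hensel's lemma lifts it to $\calW_c(R)$. Any $P \in T_x(L)$ extends to a point of $\calX(R)$, and $\Br(R) = 0$. So by (\ref{Extend}) we have $\alpha(P) = 0$ if $\ord(x) \ge 0$, and $\alpha(P) = -(\chi,x)$ if $\ord(x) < 0$. As $\chi$ is unramified over $L$, this says that
\begin{equation}
\label{Local}
\inv_L \alpha(P) = \max(0,-\ord(x))\,\chi(\Frob_L)\,.
\end{equation}
Taking $x = t$ at each place of $\F_v(t)$, we find that only the place $\infty$ contributes to (\ref{CT}), and that it contributes $\chi(\Frob_v)$. This proves (2).

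For a noncomplex $v \in S$, the implicit function theorem gives a neighborhood $\Omega_v$ of $0$ contained in the image of $W_0(K_v)$. We may assume that $S$ contains a finite place. Shrinking the neighborhood at that place, we exclude the finitely many $b \in K^\times$ which are not in $U$ or above which $\alpha$ fails to represent $T'_b$. Let $b \in K^\times$ lie in every $\Omega_v$. At each $v \in S$ both fibers have points, and there is a $P_v \in T_b(K_v)$ with $\alpha(P_v) = 0$; for noncomplex $v$ it is provided by $z$. At the remaining places we apply (\ref{Local}) with $x = b$. The sum (\ref{CT}) is then $\chi(\fd(b))$, which proves (1).
\end{proof}

\begin{Remark}
\label{Enlarge}
The conclusion persists if the $\Omega_v$ are shrunk. It also persists if a prime $v$ is added to $S$, with the valuation ring as $\Omega_v$. So one choice of $S$ and of the $\Omega_v$ serves for any finite number of pairs $(T,T')$.
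\end{Remark}

\begin{Remark}
For $K = \Q$ the theorem says that, for $b = x/y$ in lowest terms with $y>0$ and $b$ close to $0$ at the places of $S$, the pairing depends only on $y$ modulo the conductor of $\chi$. If $\chi \ne 0$, then it is not a locally constant function of $b$ for the topology defined by any finite set of places.
\end{Remark}

\section{The Torsors for Theorem \ref{Proportion}}
Fix $Y \to \PP^1_k$ and $n$ as in Theorem \ref{Proportion}. Let $U \subset \PP^1_k \setminus 0$ be the set over which the fibers are smooth, and let $J \to U$ be the relative Jacobian, which we identify with its dual. Since $\Ybar$ is simply connected, its $\ell$-adic cohomology is torsion free and vanishes in degrees $1$ and $3$. Put
\[ \Lambda = \prod_{\ell \mid n} \HH^2(\Ybar,\Z_\ell(1))\,, \]
so that $\HH^2(\Ybar,\mu_m) = \Lambda/m\Lambda$ for every $m$ dividing a power of $n$.

Our torsors come from classes $\gamma \in \HH^2(Y,\mu_m)$. The image of $\gamma$ in $\Br(Y)$ is trivial \'etale locally on $U$, because the class of the section generates $\HH^2(\,\cdot\,,\mu_m)$ on each smooth geometric fiber. The Leray spectral sequence thus gives a class in $\HH^1(U,\Pic_{Y/U})$. Using the section to write $\Pic_{Y/U} = J \times \Z$, we obtain $T^\gamma \in \HH^1(U,J)$. The map $\gamma \mapsto T^\gamma$ is additive. It commutes with extension of the ground field and with reduction modulo almost all primes.

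These torsors need not be admissible, but they become so over an extension which leaves a given part of the Galois action intact.

\begin{Lemma}
\label{Admissible}
Let $\Gamma \subset \HH^2(Y,\mu_m)$ be a finite set of classes vanishing at a $k$-point of the section, and let $M/k$ be a finite extension. There is a finite extension $K/k$, linearly disjoint from $M$, over which $T^\gamma$ is admissible for all $\gamma \in \Gamma$.
\end{Lemma}

\begin{proof}
Let $\gamma \in \Gamma$ have image $\beta \in \Br(Y)$. As $\Br(\PP^1_k) = \Br(k)$, the class $\beta$ vanishes on the whole section. Let $c \notin U$ and let $Z$ be the reduced fiber above $c$. It is a geometrically connected proper curve over $\kappa = \kappa(c)$, with a rational point at which $\beta$ vanishes. Since $\Br(\overline Z) = 0$, the restriction $\beta|_Z$ is determined by its image in $\HH^1(\kappa,\Pic \overline Z)$. The quotient $\Pic \overline Z/\Pic^0 \overline Z$ is a permutation module, so it has trivial $\HH^1$. Hence this image comes from a torsor $Q_{\gamma,c}$ under the smooth connected group $\Pic^0_{Z/\kappa}$, and $\beta|_Z$ vanishes over any extension of $\kappa$ where $Q_{\gamma,c}$ has a point.

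The product, over all $\gamma$ and $c$, of the restrictions of scalars of the $Q_{\gamma,c}$ to $k$ is geometrically integral. By Hilbert's irreducibility theorem, applied to a generically finite dominant map to affine space, it has a point over some finite extension $K$ linearly disjoint from $M$.

Now work over $K$, and let $Z$ be the reduced fiber above any $c \notin U_K$. We have $\beta|_Z = 0$, so $\gamma|_Z$ is the class of a line bundle. This bundle lifts to $Y \times_{\PP^1} \calO_c$, as $\calO_c$ is henselian and $Z$ is a curve \cite[Corollaire 21.9.12]{EGA}. By proper base change the class of the lift is $\gamma$. So $\beta$ vanishes on $Y \times_{\PP^1} \calO_c$, and $T^\gamma$ is trivial over $F_c$.
\end{proof}

The geometric genus enters through the next lemma.

\begin{Lemma}
\label{Sigma}
There is a $\sigma \in \Gal(\overline k/k)$ such that the torsion subgroup of $\Lambda/(\sigma - 1)\Lambda$ contains $(\Z/n\Z)^{2p_g}$.
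\end{Lemma}

\begin{proof}
Fix a prime $\ell \mid n$. At a place above $\ell$ the representation $\HH^2(\Ybar,\Q_\ell(1))$ is Hodge-Tate \cite{Faltings}, and exactly $2p_g$ of its weights, counted with multiplicity, are nonzero. Let $\mathfrak g$ be the Lie algebra of the image of Galois. By Sen's theorem \cite{Sen}, $\mathfrak g \otimes \C_\ell$ contains an operator whose eigenvalues are these weights. So the elementary symmetric function of degree $2p_g$ in the eigenvalues does not vanish identically on $\mathfrak g$, and some $\xi \in \mathfrak g$ has at least $2p_g$ nonzero eigenvalues.

For large $N$ the element $\exp(\ell^N\xi)$ lies in the image of Galois, is congruent to $1$ modulo $\ell^2$, and has at least $2p_g$ eigenvalues different from $1$. The last two conditions are open. By the Chebotarev density theorem they hold for a Frobenius element $\varphi$ at some prime of good reduction not dividing $n$. The congruence ensures that the eigenvalues different from $1$ are not roots of unity. The characteristic polynomial of $\varphi$ is independent of $\ell$ \cite{Deligne}, so for every $j \ge 1$ the endomorphism $\varphi^j - 1$ has rank at least $2p_g$ on each factor of $\Lambda$. Let $\sigma$ be a positive power of $\varphi$ acting trivially on $\Lambda/n\Lambda$. On each factor $\sigma - 1$ has at least $2p_g$ nonzero elementary divisors, all divisible by $n$.
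\end{proof}

\begin{Theorem}
\label{Torsors}
There exist a finite extension $K/k$, a homomorphism
\[ (\Z/n\Z)^{2p_g} \to \HH^1(U_K,J)\,, \]
a finite set $S$ of places of $K$, neighborhoods $\Omega_v$ of $0$ for the noncomplex $v \in S$, a finite abelian extension $L/K$ unramified outside $S$, and an element $\tau \in \Gal(L/K)$ with the following property. If $b \in K^\times$ lies in every $\Omega_v$ and $\fd(b)$ has Artin symbol $\tau$, then $b \in U(K)$ and specialization at $b$ gives an embedding $(\Z/n\Z)^{2p_g} \hookrightarrow \Sha(J_b/K)$.
\end{Theorem}

\begin{proof}
Take $\sigma$ as in Lemma \ref{Sigma}. Let $D$ be the torsion subgroup of $\Lambda/(\sigma-1)\Lambda$ and let $m$ be its exponent, a multiple of $n$. Let $M/k$ be the splitting field of $\Lambda/m^2\Lambda$. Replacing $k$ by the fixed field of $\sigma$ in $M$, we may assume that $\sigma$ generates $\Gal(M/k)$.

Let $\Gamma \subset \HH^2(Y,\mu_m)$ be the group of classes vanishing at a fixed $k$-point of the section. Since $\HH^1(\Ybar,\mu_m) = 0$ and $Y$ has a rational point, the Hochschild-Serre spectral sequence identifies $\Gamma$ with $(\Lambda/m\Lambda)^\sigma$. In particular $\Gamma$ is finite. Let $K$ be given by Lemma \ref{Admissible}. Applying Theorem \ref{Reciprocity} to all pairs $(T^\gamma,T^{\gamma'})$, we obtain characters $\chi_{\gamma,\gamma'}$ and, by Remark \ref{Enlarge}, a common choice of $S$ and of the $\Omega_v$. We enlarge $S$ so that it contains the primes dividing $n$, and so that $Y$ has a smooth projective model over $\calO_S$ to which the fibration, the section and the classes in $\Gamma$ extend, compatibly with the models of the $T^\gamma$.

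Because $K$ is linearly disjoint from $M$, there is a prime $v \notin S$ of $K$ whose Frobenius $\varphi$ acts on $\Lambda/m^2\Lambda$ as $\sigma$. Let $Y_v$ be the reduction of $Y$ over $\F_v$. Smooth and proper base change and the Hochschild-Serre spectral sequence give
\[ H := \HH^2(Y_v,\mu_{n^\infty}) = (\Lambda \otimes \Q/\Z)^\varphi\,, \]
and show that reduction modulo $v$ is an isomorphism $\Gamma \to \HH^2(Y_v,\mu_m) = H[m]$. The endomorphisms $\varphi - 1$ and $\sigma - 1$ of $\Lambda$ agree modulo $m^2$, and the nonzero elementary divisors of the latter divide $m$. So the elementary divisors of $\varphi - 1$ are these together with multiples of $m^2$, possibly zero. It follows that
\[ H = D' \oplus B \quad \text{with} \quad D' \simeq D \quad \text{and} \quad B[m] \subset mB\,. \]

By the Kummer sequence $H$ maps onto $\Br(Y_v)[n^\infty]$ with divisible kernel. As the fibration has a section, a theorem of Artin \cite[Theorem 3.1]{Tate} says that the Leray spectral sequence identifies $\Br(Y_v)$ with the Tate-Shafarevich group of the Jacobian of the generic fiber over $\F_v(t)$. So the Cassels-Tate pairing over $\F_v(t)$ induces a pairing on $H$ whose kernel is the maximal divisible subgroup $H_{\rm div}$. The quotient $H/H_{\rm div}$ is finite and $H[m]$ maps onto its $m$-torsion. Hence the orthogonal complement of $H[m]$ is $mH$.

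We deduce that the pairing is nondegenerate on $D'$. Indeed, any $x \in D'$ is killed by $m$, so it is orthogonal to $B[m] \subset mH$. If $x$ is also orthogonal to $D'$, then it is orthogonal to $H[m] = D' \oplus B[m]$. Thus $x \in mH = mB$, and $x = 0$.

Regard $D'$ as a subgroup of $\Gamma$. Let $L/K$ be the extension cut out by the $\chi_{\gamma,\gamma'}$, and let $\tau \in \Gal(L/K)$ be the Frobenius at $v$. For $b$ as in the statement and $\gamma,\gamma' \in D'$, the two parts of Theorem \ref{Reciprocity} show that $T^\gamma_b, T^{\gamma'}_b \in \Sha(J_b/K)$ and that
\[ \langle T^\gamma_b,T^{\gamma'}_b \rangle = \chi_{\gamma,\gamma'}(\tau) = \langle T^\gamma_v,T^{\gamma'}_v \rangle\,. \]
The right hand side is nondegenerate on $D'$, so $\gamma \mapsto T^\gamma_b$ is injective on $D'$. By the choice of $\sigma$, the group $D'$ contains $(\Z/n\Z)^{2p_g}$.
\end{proof}

Theorem \ref{Proportion} follows from Theorem \ref{Torsors} and the next lemma.

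\begin{Lemma}
The set of $b \in K^\times$ which lie in every $\Omega_v$ and for which $\fd(b)$ has Artin symbol $\tau$ has positive lower density.
\end{Lemma}

\begin{proof}
Let $d = [K:\Q]$. Choose an ideal $\fm \subset \calO_K$ whose prime factors are the finite places of $S$, which is divisible by the finite part of the conductor of $L/K$, and whose closure in $K_v$ is contained in $\Omega_v$ for each finite $v \in S$. Choose a prime $\fp \notin S$ with Artin symbol $\tau^{-1}$. Let $\Delta$ be a small ball around $(0,1)$ in $(K \otimes \R)^2$. For large real $\rho$ consider the pairs $(x,y) \in \rho\Delta$ with
\[ x \in \fp\fm\,, \quad x \ne 0\,, \quad y \in \fp\,, \quad y \equiv 1 \bmod \fm\,, \quad x\calO_K + y\calO_K = \fp\,. \]
Without the last condition their number is asymptotic to a positive multiple of $\rho^{2d}$. By M\"obius inversion the last condition multiplies this by $\prod_{\mathfrak q \nmid \fm}(1 - N\mathfrak q^{-2}) > 0$.

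If $\Delta$ is small enough, then for each such pair $b = x/y$ lies in every $\Omega_v$ and $y$ is totally positive. By Artin reciprocity $\fd(b) = y\fp^{-1}$ has symbol $\tau$. Two pairs giving the same $b$ differ by a unit all of whose conjugates are bounded independently of $\rho$, and there are finitely many such units. So we obtain $\gg \rho^{2d}$ elements $b$ of absolute height $O(\rho)$. By Schanuel's theorem \cite{Schanuel} there are only $O(\rho^{2d})$ elements of $K$ of such height.
\end{proof}

\begin{Remark}
The group $(\Z/n\Z)^{2p_g}$ of Theorem \ref{Torsors} embeds in $\Br(Y_K)/\Br(K)$. This quotient is finite when $Y$ is a K3 surface \cite{SkorobogatovZarhin}. So already in that case the construction requires $K$ to vary with $n$.
\end{Remark}

\section{The Pencils for Theorem \ref{AllFibers}}
Choose $n \ge 2$ and $r \ge 1$ such that $G$ embeds in $(\Z/n\Z)^{2r}$, and let $Y \to \PP^1_\Q$ be the minimal elliptic surface with Weierstrass equation
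\[ y^2 = x^3 + x + t^{6(r+1)}\,. \]
It has $p_g = r$ and nonconstant $j$-invariant. Apply Theorem \ref{Torsors} to $Y$. We will pull back the resulting torsors along the following map.

\begin{Lemma}
\label{BaseChange}
There is a nonconstant $f : \PP^1_K \to \PP^1_K$ such that, for every $s \in \PP^1(K)$, the value $f(s)$ belongs to $K^\times$, lies in every $\Omega_v$, and has denominator $\fd(f(s))$ with Artin symbol $\tau$.
\end{Lemma}

\begin{proof}
Adding primes to $S$, with the valuation rings as neighborhoods, we may assume that $\calO_S$ is a principal ideal domain. Choose a prime $\fp \notin S$ with Artin symbol $\tau$, and let $\pi$ generate $\fp\calO_S$. Let $e$ be the exponent of $\Gal(L/K)$.

By weak approximation there are distinct monic quadratic polynomials $q_1,q_2 \in K[s]$ which are integral at $\fp$, irreducible modulo $\fp$, and irreducible over $K_v$ for every noncomplex $v \in S$. The function $q_1/q_2$ takes unit values on $\PP^1(K_\fp)$. For each noncomplex $v \in S$ it has no pole on the compact set $\PP^1(K_v)$, and so is bounded there. Put
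\[ f(s) = \frac{1}{\pi}\left( a\,\frac{q_1(s)}{q_2(s)} \right)^{e}\,, \]
where $a \in K^\times$ is a unit at $\fp$ and is small enough at each noncomplex $v \in S$ that $f(\PP^1(K_v)) \subset \Omega_v$.

Let $s \in \PP^1(K)$. Then $f(s)$ has valuation $-1$ at $\fp$, and valuation divisible by $e$ at every other prime outside $S$. Hence $\fd(f(s))$ is the product of $\fp$ and an $e$-th power, and its Artin symbol is $\tau$.
\end{proof}

Let $V = f^{-1}(U_K)$ and $E = f^*J$, and define $G \to \HH^1(V,E)$ by pulling back the homomorphism of Theorem \ref{Torsors}. By that theorem and Lemma \ref{BaseChange}, $V$ contains $\PP^1(K)$, and specialization at any $s \in \PP^1(K)$ embeds $G$ in $\Sha(E_s) = \Sha(J_{f(s)}/K)$. The $j$-invariant of $E$ is nonconstant because $f$ is. This proves Theorem \ref{AllFibers}.

\begin{Remark}
\label{OverQ}
Let $V_0 \subset \PP^1_\Q$ be the complement of the image of $\PP^1_K \setminus V$. It contains $\PP^1(\Q)$. Restricting scalars from $V_0 \times_\Q K$ to $V_0$ turns $E$ into a nonisotrivial abelian scheme $A \to V_0$ of relative dimension $[K:\Q]$, and Shapiro's lemma gives $\Sha(A_s/\Q) = \Sha(E_s/K)$. So for every $n$ there is a one-parameter family of torsors under abelian varieties over $\Q$ in which every rational fiber is an element of order $n$ in $\Sha$.
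\end{Remark}

\end{document}
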